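\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{coralpha}[thmalpha]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}
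\newcommand{\cZ}{\mathcal Z}
\newcommand{\fA}{\mathfrak A}\newcommand{\fL}{\mathfrak L}
\newcommand{\fM}{\mathfrak M}\newcommand{\fR}{\mathfrak R}
\newcommand{\bbZ}{\mathbb Z}\newcommand{\bbC}{\mathbb C}
\newcommand{\oY}{\overline Y}
\newcommand{\su}{\mathsf u}\newcommand{\sd}{\mathsf d}\newcommand{\so}{\mathsf o}
\newcommand{\Hilb}{\mathsf{Hilb}}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nat}{Nat}\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}

\title{Classification of critical states with fusion category symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify pure states of a spin chain with fusion category symmetry $\cC$ without assuming a spectral gap. States are compared by a symmetric unitary and a symmetric circuit of finite depth, whose gates are finite but of unbounded size. For critical states, meaning those with Haag duality and a half-chain algebra of type $\mathrm{III}_1$, the classes correspond bijectively to condensable algebras in the Drinfeld center of $\cC$. The same algebras classify all periodic pure states if gates may couple the two ends of the chain. Every class contains a ground state of an explicit frustration-free Hamiltonian. The main tool is an equivariant form, for AF-actions, of theorems of Powers and of Kishimoto, Ozawa and Sakai.
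\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fusion categories act on spin chains by matrix product operators (MPOs). Chen, Hern\'andez Palomares and Jones \cite{CHJ} recognized these symmetries as AF-actions, and classified AF-actions by K-theory. They presented their theorem as a first step toward classifying the symmetric \emph{states} of a chain, critical states included. The goal of this paper is to give such a classification.

Physics predicts the answer. Gapped phases with symmetry $\cC$ should correspond to $\cC$-module categories \cite{TW}, or equivalently to Lagrangian algebras in the center $\cZ(\cC)$. This picture has been worked out for matrix product states \cite{GLM} and for commuting projector models \cite{In,MYL}. For finite groups, Ogata \cite{Og} classified the symmetric pure states with the split property. Without a gap, the expected invariant is an arbitrary \emph{condensable algebra}, that is, a connected commutative Q-system in $\cZ(\cC)$ \cite{CW,BPSW}.

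Less is known rigorously in the gapless case. Evans and Jones \cite{EJ} attach a connected Q-system $H_\omega\in\cZ(\cC)$ to each pure state $\omega$ of the algebra of symmetric operators, and show that finite depth circuits preserve it. They also prove, by a non-constructive argument, that gapless symmetric states exist. The lattice constructions of \cite{BBST} produce gapless phases from an input model with a smaller symmetry. We show that $H_\omega$ is a complete invariant, determine its range, and realize every value by a Hamiltonian.

The symmetric operators on an interval $I$ form the algebra $A_I=\End_\cD(X^{\otimes I})$. Here $\cD$ is a unitary fusion category Morita equivalent to $\cC$, so that $\cZ(\cD)\simeq\cZ(\cC)$, and $X\in\cD$ describes one site. We assume that $\dim X>1$ and that some power of $X$ contains every simple object. Let $A$ be the inductive limit of the $A_I$. We compare states of $A$ using two kinds of automorphism.
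\begin{itemize}
\item A \emph{local layer} is a product $\prod_B\Ad(u_B)$, where $B$ runs through a partition of $\bbZ$ into finite intervals and $u_B\in A_B$ is unitary. The lengths of the intervals need not be bounded.
\item A \emph{folded layer} is a product $\prod_n\Ad(u_n)$ with unitaries $u_n\in A_{L_n}\otimes A_{R_n}$. Here $I_0\subset I_1\subset\cdots$ are intervals exhausting $\bbZ$, and $L_n,R_n$ are the left and right parts of $I_{n+1}\setminus I_n$. Such a gate can entangle the two ends of the chain, but cannot carry charge between them.
\end{itemize}
We write $\omega\approx\omega'$ if the two states differ by an inner automorphism and finitely many local layers, and $\omega\sim\omega'$ if folded layers are used instead. The first relation implies the second.

A pure state with GNS representation $\pi$ satisfies \emph{Haag duality} if $\pi(A_{\le0})'=\pi(A_{>0})''$. We call it \emph{critical} if, in addition, this algebra has type $\mathrm{III}_1$. Critical free fermion chains are the standard examples \cite{KMSW,vLSW}. A state is \emph{periodic} if some nonzero translation fixes it. Our main result is the following.

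\begin{thmalpha}\label{A}
If $\omega$ is critical, then $H_\omega$ is condensable. Two critical states satisfy $\omega\approx\omega'$ if and only if $H_\omega\cong H_{\omega'}$.
\end{thmalpha}

Folded layers remove the need for any analytic hypothesis.

\begin{thmalpha}\label{B}
Two pure states satisfy $\omega\sim\omega'$ if and only if $H_\omega\cong H_{\omega'}$. If $\omega$ is pure and periodic, then $H_\omega$ is condensable.
\end{thmalpha}

In both theorems two layers suffice. The next result gives the range of the invariant.

\begin{thmalpha}\label{C}
For every condensable algebra $L\in\cZ(\cD)$ there is a periodic critical state $\omega$ with $H_\omega\cong L$. It is a ground state of an explicit periodic, finite range, frustration-free Hamiltonian, and it is the thermodynamic limit of the ground states of the corresponding open chains.
\end{thmalpha}

\begin{coralpha}
The map $\omega\mapsto H_\omega$ identifies each of the following with the set of isomorphism classes of condensable algebras in $\cZ(\cC)$: critical states modulo $\approx$; periodic critical states modulo $\approx$; periodic pure states modulo $\sim$.
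\end{coralpha}

The case $L=1$ of Theorem \ref{C} gives explicit critical ground states in which the symmetry is completely unbroken. This holds for every unitary fusion category, including the Haagerup categories.

Theorems \ref{A} and \ref{B} come from one statement about AF-actions, Theorem \ref{powers}. Without symmetry, it goes back to Powers \cite{Pow} and Bratteli \cite{Br}; see also \cite{FKK}. It implies an equivariant version of the homogeneity theorem of Kishimoto, Ozawa and Sakai \cite{KOS}.

\begin{thmalpha}\label{E}
Consider a full AF-action (Definition \ref{full}) of a unitary fusion category $\cC$ on an infinite dimensional AF-algebra. Two pure states differ by an inner automorphism and finitely many equivariant layers if and only if their Q-systems in $\cC$ are isomorphic.
\end{thmalpha}

For Theorem \ref{A} we combine Theorem \ref{powers} with Popa's classification of finite depth subfactors \cite{Popa}. The models in Theorem \ref{C} are categorical versions of the colored Motzkin chains of \cite{BCMNS,MS}. We analyze them by adapting the operator-valued matrix product states of \cite{BJKW}.

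We should say what is not claimed. Since the gates are unbounded in size, our equivalence relations forget critical exponents and the rate of entanglement growth. Haag duality is a hypothesis of Theorem \ref{A}; we verify it for our models but not for general ground states. Our Hamiltonians have other infinite volume ground states besides $\omega$, and we do not assert that they have conformal scaling limits.

\subsection{The invariant for group symmetries}
The following description is only for orientation. Let a finite group $G$ act on-site on an ordinary spin chain, so that $\cD=\Rep(G)$ and $A$ is the fixed point algebra. An invariant pure state of the whole chain gives an action of $G$ on the half-chain factor. Let $N\trianglelefteq G$ be the subgroup that acts by inner automorphisms $\Ad(u_n)$. Then
\[
u_mu_n=\mu(m,n)u_{mn},\qquad g(u_{g^{-1}ng})=\lambda(g,n)u_n
\]
for scalars $\lambda,\mu$, whose class is the characteristic invariant of V.~Jones \cite{VJ}. The same data, together with a subgroup recording symmetry breaking, parametrize the condensable algebras in $\cZ(\Rep G)$ \cite{Dav2}. For split states $N=G$, and $[\mu]$ is Ogata's index. The case $N\neq G$ is special to gapless systems, and includes the intrinsically gapless phases of \cite{TVV}.

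\subsection*{Outline}
Section \ref{sec:prelim} collects the categorical background. In Section \ref{sec:comp} we classify the completions of an AF-action, define the invariant, and prove Theorem \ref{E}. Section \ref{sec:states} proves Theorems \ref{A} and \ref{B}. In Section \ref{sec:ex} we construct the models and prove Theorem \ref{C}.

\section{Preliminaries}\label{sec:prelim}

All functors are $*$-functors and all coherence maps are unitary. We complete $\rm C^*$-categories under finite direct sums and subobjects. Our $\rm W^*$-categories also have countable direct sums, their morphism spaces have separable preduals, and functors between them are normal. We write $\Hilb$ for the category of separable Hilbert spaces.

An object $y$ of a $\rm W^*$-category is a \emph{generator} if every object embeds in $y^{\oplus\infty}$. It is \emph{properly infinite} if $y\cong y\oplus y$. By comparison of projections, any two properly infinite generators are unitarily isomorphic.

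\subsection{Q-systems}
We normalize Q-systems and their modules so that multiplication and action maps are coisometries \cite{CHJP}. Thus $b\otimes_Qb'$ is a subobject of $b\otimes b'$. The half-braiding of $z\in\cZ(\cD)$ is denoted $e_{z,a}:z\otimes a\to a\otimes z$. If $\cW$ is a left $\cD$-module category, the half-braiding makes $z\rhd-$ a module functor. We write $\Nat_\cD(z\rhd-,\id)$ for the space of module natural transformations to the identity. We use four known facts.

\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item\label{F1} A finitely semisimple left $\cC$-module category has the form $\cC_Q$ for a Q-system $Q$. Module functors $\cC_Q\to\cN$ are the same as left $Q$-modules in $\cN$. Taking internal endomorphisms identifies indecomposable module categories, with a chosen simple object, with connected Q-systems. Every connected separable algebra is isomorphic to a Q-system, which is unique up to unitary isomorphism \cite{EGNO,CGGH,Reu}.

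\item\label{F2} Let $F:\cD\to\cE$ be a dominant unitary tensor functor into an indecomposable unitary multifusion category, with right adjoint $R$. Then $L=R(1)$ is a condensable algebra in $\cZ(\cD)$. The space $\cZ(\cD)(z,L)$ consists of the morphisms $Fz\to1$ compatible with the half-braiding, and multiplication is their tensor product. The isomorphisms $\cE(Fa,Fb)\cong\cD(a,b\otimes L)$ identify $\cE$ with $\cD_L$, and $F$ with the free module functor. See \cite[\S5]{BN} and \cite[\S3]{DMNO}; the argument is the projection formula and does not require a simple unit in $\cE$. By \cite{Reu}, $L$ determines $(\cE,F)$ up to unitary equivalence.

\item\label{F3} Let $Q\in\cD$ be a connected Q-system. The functor $z\mapsto z\otimes Q$ is an equivalence $\cZ(\cD)\simeq\cZ({}_Q\cD_Q)$. A bimodule map $f:z\otimes Q\to Q$ defines maps $f_b=(1_b\otimes_Qf)\circ e_{z,b}:z\otimes b\to b$ for $b\in\cD_Q$. These families are exactly the elements of $\Nat_\cD(z\rhd-,\id)$ on $\cD_Q$. For each fusion subcategory $\cF\subset{}_Q\cD_Q$ there is a condensable algebra $L(Q,\cF)$ with
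\[
\cZ(\cD)(z,L(Q,\cF))=\{f: f_a=f\otimes_Q1_a\text{ for all }a\in\cF\}
\]
and multiplication $\otimes_Q$. Every condensable algebra has this form. Indeed, these are the condensable subalgebras of the Lagrangian algebras \cite[Proposition 4.8, Theorem 4.10]{DMNO}. Every condensable algebra lies in a Lagrangian one, because its category of local modules is Witt trivial and hence is a Drinfeld center \cite[\S5]{DMNO}.

\item\label{F4} Let $M$ be the hyperfinite $\mathrm{III}_1$ factor, which is unique by \cite{Haa}. Two fully faithful unitary tensor functors from a unitary fusion category to $\End(M)$ differ by an automorphism of $M$ and a unitary monoidal natural isomorphism. This is Popa's theorem \cite{Popa}, in the form given in \cite[Theorem 2.2]{Iz}.
\end{enumerate}

\subsection{AF-actions}
Following \cite{CHJ}, an \emph{enriched Bratteli diagram} is a sequence
\[
\cM_0\to\cM_1\to\cM_2\to\cdots
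\]
of finitely semisimple $\cC$-module categories and faithful module functors. We use left modules; everything applies equally to right modules. Let $F_{k,n}:\cM_n\to\cM_k$ be the composite functors. Let $\fM$ be the inductive limit $\rm C^*$-category, with module functors $\Lambda_n=\Lambda_kF_{k,n}:\cM_n\to\fM$. Morphisms in the image of $\Lambda_n$ are said to have \emph{level} $n$.

\begin{defn}\label{full}
The diagram is \emph{full} if for every $n$ there is $k>n$ such that $F_{k,n}$ contains every irreducible module functor $\cM_n\to\cM_k$.
\end{defn}

Fix a nonzero object $x_0\in\cM_0$, which we also regard as an object of $\fM$. If the diagram is full, every object of $\fM$ embeds in a finite multiple of $x_0$, and the AF-algebra $\End_\fM(x_0)$ is simple. The module structure of $\fM$ is an AF-action on this algebra.

Let $G_{n,k}$ be the algebra of module natural endomorphisms of $F_{k,n}$. A \emph{gate} is a unitary $u\in G_{n,k}$. It defines unitaries $u_x\in\End_\fM(x)$ of level $k$, for $x\in\cM_0$. They satisfy $u_{c\rhd x}=1_c\rhd u_x$ and commute with all morphisms of level $n$. Hence $\Ad(u)$ is a module automorphism of $\fM$.

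A \emph{layer} is a product $\prod_i\Ad(u_i)$ with $u_i\in G_{n_i,n_{i+1}}$ and $n_0<n_1<\cdots$. The gates of a layer commute, and only finitely many of them move a given morphism of finite level. So a layer is again a module automorphism of $\fM$.

\subsection{Spin chains}\label{chains}
By \cite{CHJ}, an MPO action of $\cC$ amounts to a $\cC$-module category $\cV$ and a module endofunctor $X$. When $\cV$ is indecomposable, $X$ is an object of the fusion category $\cD=\End_\cC(\cV)$, and $\End_\cD(X^n)$ is the algebra of symmetric operators on $n$ sites. From now on $(\cD,X)$ is as in the introduction. Large powers of $X$ contain any given object. Replacing $X$ by a power, which we call \emph{blocking}, does not change $A$.

To each $I=(j,k]$, with integers $j\le k$, assign a copy of $\cD$ with the left $\cZ(\cD)$-action $z\rhd a=z\otimes a$. To $I\subset(j',k']$ assign the functor $a\mapsto X^{j-j'}\otimes a\otimes X^{k'-k}$, which is a module functor by means of the half-braidings. Let $\fA$ be the limit, with functors $\Lambda_I:\cD\to\fA$. The object $o=\Lambda_I(X^{I})$ does not depend on $I$, and $\End(o)=A$. The resulting AF-action of $\cZ(\cD)$ on $A$ is the action by DHR bimodules \cite{J}.

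The $\cZ(\cD)$-module endofunctors of $\cD$ form the category $\cD\boxtimes\cD^{\rm rev}$, acting by left and right multiplication \cite[\S\S7.12--7.13]{EGNO}. Therefore any exhausting sequence of intervals gives a full diagram, and its layers are the folded layers. Every local layer is a folded layer up to an inner automorphism.

We abbreviate $\Lambda_{(0,0]}(a)$ to $a$; this is the chain with $a$ inserted between sites $0$ and $1$. The two half-chains give categories $\fL$ and $\fR$ with
\[
\fL(a,b)=\varinjlim\cD(X^n\otimes a,X^n\otimes b),\qquad
\fR(a,b)=\varinjlim\cD(a\otimes X^n,b\otimes X^n).
\]
They are limits of full diagrams of right and left $\cD$-module categories, respectively. Their gates are unitaries of $A$ supported on intervals in the respective half-line. For $f\in\fL(a,b)$ and $g\in\fR(c,d)$ we have $f\otimes g\in\fA(a\otimes c,b\otimes d)$.

These morphisms generate $\fA$. Indeed, by semisimplicity every morphism $P\otimes P'\to R\otimes R'$ in $\cD$ is a sum of composites $(f\otimes1)(1\otimes g)$ with $g:P'\to c\otimes R'$ and $f:P\otimes c\to R$.

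\section{Completions of AF-actions}\label{sec:comp}

In this section $\fM$ is the limit of a full enriched Bratteli diagram over $\cC$.

\begin{defn}
Let $\cN$ be a $\cC$-module $\rm W^*$-category. A module functor $\Phi:\fM\to\cN$ is a \emph{completion} if $\Phi(x_0)$ is a generator and $\Phi(\fM(x,y))$ is weakly dense in $\cN(\Phi x,\Phi y)$ for all $x,y$. It is \emph{properly infinite} if $\Phi(x_0)$ is.
\end{defn}

We write $\Phi_n=\Phi\Lambda_n:\cM_n\to\cN$.

\begin{lem}\label{stage}
Let $\Phi,\Psi:\fM\to\cN$ be properly infinite completions, and let $n\ge0$.
\begin{enumerate}
\item The module functors $\Phi_n$ and $\Psi_n$ are unitarily isomorphic.
\item Every unitary module automorphism of $\Phi_n$ is a strong$^*$ limit of unitaries $\Phi(u)$ with $u\in\bigcup_kG_{n,k}$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\cM_n=\cC_Q$. By \ref{F1}, $\Phi_n$ is the left $Q$-module $y=\Phi_n(Q)$.

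(1) Every $Q$-module $y'$ is a summand of $Q\rhd y'$. Hence the free module $y_0=Q\rhd\Phi(x_0)$ is a properly infinite generator of the category of $Q$-modules in $\cN$. It is the image under $\Phi_k$ of a $Q$-module in $\cM_k$. Choose $k$ as in Definition \ref{full}. Then that module embeds in a finite multiple of $F_{k,n}(Q)$, so $y_0$ embeds in a finite multiple of $y$.

It follows that $y$ is a generator. It has no nonzero finite central summand, since $y_0$ has none. Thus $y$ is a properly infinite generator, and the same is true of $\Psi_n(Q)$.

(2) Let $\mu:Q\rhd y\to y$ be the action. The map $f\mapsto\mu(1_Q\rhd f)\mu^*$ is a normal conditional expectation of $\End(y)$ onto $\End_Q(y)$. It maps $\Phi(\End(F_{k,n}Q))$ into $\Phi(G_{n,k})$. So $\bigcup_k\Phi(G_{n,k})$ is weakly dense in $\End_Q(y)$. Apply the Kaplansky density theorem.
\end{proof}

\begin{thm}\label{powers}
Let $\Phi,\Psi:\fM\to\cN$ be properly infinite completions. Then there are layers $\alpha,\beta$ such that $\Phi\alpha$ and $\Psi\beta$ are unitarily isomorphic module functors.
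\end{thm}

\begin{proof}
We construct integers $0=n_0<n_1<\cdots$, unitary module isomorphisms $w_i:\Phi_{n_i}\to\Psi_{n_i}$, and gates $u_i\in G_{n_i,n_{i+2}}$. Let $U_i$ be the product of the $u_j$ with $j<i$ even, and $V_i$ the product of those with $j<i$ odd. Restricting $w_i$ to $\cM_0$, put
\[
W_i=\Psi(V_i)\,w_i\,\Phi(U_i)^*:\Phi_0\to\Psi_0 .
\]
Fix a complete metric for the strong$^*$ topology on the unitary module isomorphisms $\Phi_0\to\Psi_0$. We arrange that $W_{i+1}$ is within $2^{-i}$ of $W_i$.

Start with $n_1=1$ and any $w_0$. Suppose that $n_0,\dots,n_{i+1}$, $w_0,\dots,w_i$ and $u_0,\dots,u_{i-1}$ have been chosen. Choose any $w_{i+1}$ by Lemma \ref{stage}(1), and restrict it to $\cM_{n_i}$.
\begin{itemize}
\item If $i$ is even, use Lemma \ref{stage}(2) to choose $u_i$ with $\Phi(u_i)$ close to $w_i^*w_{i+1}$. Then $w_{i+1}\Phi(u_i)^*$ is close to $w_i$.
\item If $i$ is odd, choose $u_i$ with $\Psi(u_i)$ close to $w_iw_{i+1}^*$. Then $\Psi(u_i)w_{i+1}$ is close to $w_i$.
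\end{itemize}
In either case $W_{i+1}$ is as close to $W_i$ as we wish. Now choose $n_{i+2}>n_{i+1}$ with $u_i\in G_{n_i,n_{i+2}}$.

The $W_i$ converge to a unitary module isomorphism $W:\Phi_0\to\Psi_0$. The even gates form a layer $\alpha$, and the odd gates form a layer $\beta$. Let $f\in\fM(x,y)$ have level at most $n_i$, with $x,y\in\cM_0$. Then $w_i\Phi(f)=\Psi(f)w_i$, while $U_ifU_i^*=\alpha(f)$ and $V_ifV_i^*=\beta(f)$. Therefore $W_i\Phi(\alpha f)=\Psi(\beta f)W_i$. Letting $i\to\infty$ shows that $W$ is natural for all morphisms of finite level, hence for all morphisms.
\end{proof}

\subsection{The invariant}
Let $\Rep(\fM)$ be the category of functors $\fM\to\Hilb$. Evaluation at $x_0$ identifies it with the category of representations of $\End_\fM(x_0)$. It is a right $\cC$-module category, with $(\pi\lhd c)(x)=\pi(c\rhd x)$.

Let $\pi$ be irreducible. The partial trace over $c$ is a state on $\End(\pi\lhd c)$ that satisfies a Pimsner--Popa inequality. So this algebra is finite dimensional, and $\pi$ generates a finitely semisimple indecomposable module category $\cP_\pi$.

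\begin{defn}[cf.\ \cite{EJ}]
For a pure state $\omega$ with GNS representation $\pi$, let $H_\omega\in\cC$ be the internal endomorphism algebra of $\pi$. It is the connected Q-system with
\[
\cC(c,H_\omega)=\Hom(\pi\lhd c,\pi).
\]
The product of $S:\pi\lhd c'\to\pi$ and $T:\pi\lhd c\to\pi$ is $T\circ(S\lhd c)$.
\end{defn}

For a spin chain we apply this definition to the action of $\cZ(\cD)$ on $\fA$.

\begin{proof}[Proof of Theorem \ref{E}]
Inner automorphisms do not change the class of $\pi$. A layer induces a module autoequivalence of $\Rep(\fM)$. So both preserve $H_\omega$.

Conversely, suppose $H_\omega\cong H_{\omega'}$. By \ref{F1} there is a module equivalence $\Theta:\cP_\pi\to\cP_{\pi'}$ taking $\pi$ to $\pi'$. Let $\cN$ be the $\rm W^*$-category of functors $\cP_\pi\to\Hilb$, with $(c\rhd N)(\rho)=N(\rho\lhd c)$. Define module functors $\Phi,\Psi:\fM\to\cN$ by
\[
\Phi(x)(\rho)=\rho(x),\qquad \Psi(x)(\rho)=(\Theta\rho)(x).
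\]
The simple objects of $\cP_\pi$ are finitely many inequivalent irreducible representations of a simple infinite dimensional algebra. They are therefore infinite dimensional, and the bicommutant theorem shows that $\Phi$ is a properly infinite completion. The same holds for $\Psi$.

By Theorem \ref{powers}, $\Phi\alpha\cong\Psi\beta$ for some layers $\alpha,\beta$. Evaluating at $\pi$ gives $\pi\alpha\cong\pi'\beta$. Thus the pure states $\omega\alpha\beta^{-1}$ and $\omega'$ have equivalent GNS representations. By Kadison transitivity they differ by an inner automorphism.
\end{proof}

\section{Symmetric states of spin chains}\label{sec:states}

\subsection{Periodic states}

\begin{prop}\label{periodic}
If $\omega$ is a periodic pure state of $A$, then $H_\omega$ is commutative.
\end{prop}

\begin{proof}
We show that every intertwiner $\pi\lhd z\to\pi$ is built from local morphisms pushed to $-\infty$.

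Let $t\in\cD(z\otimes X^I,X^I)$. If $y=\Lambda_K(a)$ with $K$ to the right of $I$, then $t\otimes1$ defines a morphism $t_y\in\fA(z\rhd y,y)$. This family is natural for morphisms coming from such intervals $K$. For $z'\in\cZ(\cD)$, naturality of the half-braiding of $z'$ gives
\begin{equation}\label{cross}
t_{z'\rhd y}=(z'\rhd t_y)\circ(e_{z',z}^{-1}\rhd1_y).
\end{equation}
Let $p$ be a period of $\omega$, and let $t^{(n)}$ be the translate of $t$ by $-np$. Along any ultrafilter with $n\to\infty$, the weak limits $T_y=\lim\pi(t^{(n)}_y)$ form an intertwiner $T:\pi\lhd z\to\pi$.

Such limits span the finite dimensional Hilbert space $\Hom(\pi\lhd z,\pi)$, whose inner product is $TT'^*\in\bbC$. To see this, let $T'\neq0$ and let $\Omega\in\pi(o)$ be the GNS vector. Since $\Omega$ is cyclic, $T_o'^*\Omega\neq0$, and there is a local $t$ with $\langle\Omega,\pi(t_o)T_o'^*\Omega\rangle\ne0$. Translation by $p$ is a module automorphism of $\fA$ that preserves $(\pi,\Omega)$. It therefore induces a unitary $\tau$ on $\Hom(\pi\lhd z,\pi)$ with
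\[
\langle\Omega,\pi(t^{(n)}_o)T_o'^*\Omega\rangle=\langle\Omega,\pi(t_o)(\tau^nT')_o^*\Omega\rangle .
\]
Take the limit along a sequence with $\tau^n\to1$. The resulting $T$ has $TT'^*\neq0$. So no nonzero $T'$ is orthogonal to all the limits.

Now let $T$ be such a limit, and let $S:\pi\lhd z'\to\pi$ be arbitrary. By \eqref{cross} and naturality of $S$,
\[
S_o\,\pi(t^{(n)}_{z'\rhd o})=\pi(t^{(n)}_o)\,S_{z\rhd o}\,\pi(e_{z',z}^{-1}\rhd1_o).
\]
In the limit, $S\circ(T\lhd z')=T\circ(S\lhd z)\circ(\pi\lhd e_{z',z}^{-1})$. By linearity this holds for all $T$, which is commutativity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Apply Theorem \ref{E} to the diagram defining $\fA$, whose layers are the folded layers, and use Proposition \ref{periodic}.
\end{proof}

\subsection{The half-chain module category}
Let $\pi\in\Rep(\fA)$. The category $\Rep(\fL)$ is a left $\cD$-module category, with $(c\rhd\rho)(a)=\rho(a\otimes c)$. We have a module functor
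\[
\Phi_R:\fR\to\Rep(\fL),\qquad\Phi_R(c)=\pi(-\otimes c).
\]
Let $\cW_\pi\subset\Rep(\fL)$ be the full $\rm W^*$-subcategory with generator $\Phi_R(1)$. It is closed under the action of $\cD$. Since $\End(\Phi_R(1))=\pi(A_{\le0})'$, Haag duality says precisely that $\Phi_R:\fR\to\cW_\pi$ is a completion.

Let $\cW_\pi^\vee$ be the right $\cD$-module category of normal functors $\cW_\pi\to\Hilb$. Evaluation, $\Phi_L(a)(\rho)=\rho(a)$, defines a module functor $\Phi_L:\fL\to\cW_\pi^\vee$. By the bicommutant theorem it is always a completion, with $\End(\Phi_L(1))=\pi(A_{\le0})''$. The two functors recover $\pi$:
\begin{equation}\label{pair}
\pi(a\otimes c)=\Phi_L(a)\big(\Phi_R(c)\big).
\end{equation}

\begin{prop}\label{center}
Suppose $\pi$ satisfies Haag duality. For $z\in\cZ(\cD)$ there is a natural isomorphism
\[
\Hom(\pi\lhd z,\pi)\cong\Nat_\cD(z\rhd-,\id_{\cW_\pi}),
\]
compatible with composition. In particular, if $\pi$ is the GNS representation of a pure state $\omega$, then $H_\omega$ is the full center of $\cW_\pi$ in the sense of \cite{Dav1}.
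\end{prop}

\begin{proof}
Given maps $T_a:\pi(z\otimes a)\to\pi(a)$, put
\[
\eta_{a,c}=T_{a\otimes c}\circ\pi(e_{z,a}^{-1}\otimes1_c):\pi(a\otimes z\otimes c)\to\pi(a\otimes c).
\]
The families arising in this way are those with $\eta_{a\otimes b,c}\circ\pi(1\otimes e_{z,b}\otimes1)=\eta_{a,b\otimes c}$.

For $f\in\fL(a,b)$ we have $z\rhd f=e_{z,b}^{-1}(f\otimes1_z)e_{z,a}$. For $g$ in $\fR$ we have $z\rhd g=1_z\otimes g$. These morphisms generate $\fA$. Hence $T$ is an intertwiner if and only if $\eta$ is natural in $a\in\fL$ and in $c\in\fR$.

Naturality in $a$ says that $\eta_{-,c}$ is a morphism $z\rhd\Phi_R(c)\to\Phi_R(c)$ in $\cW_\pi$. Since $\Phi_R$ is a completion, naturality in $c$ says that these morphisms extend uniquely to a natural transformation on $\cW_\pi$. The relation above is the module condition. Compatibility with composition is immediate from $\eta_{1,c}=T_c$.
\end{proof}

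\begin{prop}\label{image}
Let $\omega$ be a pure state with Haag duality. Let $\cE$ be the full subcategory of $\End(\cW_\pi)$ generated by the functors $a\rhd-$. Then $\cE$ is an indecomposable unitary multifusion category, and $H_\omega$ is the condensable algebra that \ref{F2} assigns to $\cD\to\cE$.
\end{prop}

\begin{proof}
Let $z=\bigoplus_cc\otimes a\otimes\overline c$ be the object of $\cZ(\cD)$ induced from $a$, where $c$ runs over the simple objects. The usual induction formula sends a natural transformation $\eta:a\rhd-\to\id$ to a module natural transformation $z\rhd-\to\id$. Its $c$-th component is a positive multiple of $1_c\rhd\eta_{\overline c\rhd-}$ followed by the evaluation $c\otimes\overline c\to1$. The component $c=1$ is $\eta$, so induction is injective.

By Proposition \ref{center}, the space of such $\eta$ is finite dimensional. By Frobenius reciprocity, so are all morphism spaces of $\cE$. Thus $\cE$ is multifusion. It is indecomposable because $\Nat_\cD(\id,\id)=\End(\pi)=\bbC$. Finally, the descriptions of $\cZ(\cD)(z,-)$ and of multiplication in \ref{F2} and in Proposition \ref{center} coincide.
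\end{proof}

In particular $\pi(A_{\le0})''$, whose center is $\End_\cE(1)$, is a finite direct sum of factors.

\subsection{Classification}

\begin{thm}\label{wstar}
Let $\omega,\omega'$ be pure states with Haag duality whose half-chain algebras are all properly infinite. Then $\omega\approx\omega'$ if and only if $\cW_\pi\simeq\cW_{\pi'}$ as $\cD$-module categories.
\end{thm}

\begin{proof}
Up to an inner automorphism, a local layer has no gate across the cut. It then acts on $\fL$ by a module automorphism, which preserves the class of $\cW_\pi$.

Conversely, identify $\cW_\pi$ with $\cW_{\pi'}$, and hence also their duals. Theorem \ref{powers} gives layers of $\fL$ and $\fR$ and unitary module isomorphisms
\[
\Phi_L\alpha_L\cong\Phi_L'\beta_L,\qquad\Phi_R\alpha_R\cong\Phi_R'\beta_R .
\]
The gates of $\alpha_L$ and $\alpha_R$ together form a local layer $\alpha$, with $\alpha(f\otimes g)=\alpha_L(f)\otimes\alpha_R(g)$. Define $\beta$ in the same way.

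By \eqref{pair}, the two isomorphisms give unitaries $\pi(a\otimes c)\to\pi'(a\otimes c)$. These depend only on $a\otimes c$, because both isomorphisms are module transformations. They intertwine $\pi\alpha$ with $\pi'\beta$ on the morphisms $f\otimes g$, which generate $\fA$. So $\pi\alpha\cong\pi'\beta$, and Kadison transitivity finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The algebra $H_\omega$ is condensable by Proposition \ref{image}. It is invariant under $\approx$ by Theorem \ref{B}.

Suppose $H_\omega\cong H_{\omega'}$. By Proposition \ref{image} and \ref{F2}, the actions of $\cD$ on $\cW=\cW_\pi$ and $\cW'=\cW_{\pi'}$ factor through one functor $\cD\to\cE$, and $\cE$ acts fully faithfully on both. Write the unit of $\cE$ as a sum of simple objects $1_i$. Correspondingly $\cE=\bigoplus\cE_{ij}$, $\cW=\bigoplus\cW_i$ and $\cW'=\bigoplus\cW_i'$.

The categories $\cW_1$ and $\cW_1'$ have generators whose endomorphism algebras are $\mathrm{III}_1$ factors. These factors are hyperfinite, because $A_{>0}$ is AF. By \ref{F4}, $\cW_1\simeq\cW_1'$ as $\cE_{11}$-module categories.

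Choose nonzero objects $x_i\in\cE_{1i}$, and let $P_i=x_i\otimes\overline{x_i}$, a Q-system in $\cE_{11}$. The functor $x_i\rhd-$ identifies $\cW_i$ with the category of left $P_i$-modules in $\cW_1$. Likewise $\cE_{ij}$ is the category of $P_i$-$P_j$ bimodules in $\cE_{11}$, acting by relative tensor product. The same description applies to $\cW'$. Hence $\cW\simeq\cW'$ over $\cE$, and so over $\cD$. Apply Theorem \ref{wstar}.
\end{proof}

\begin{rem}
If the half-chain algebra has type I, then $\cW_\pi$ is the completion of a finitely semisimple module category. Its full center is Lagrangian and determines it \cite[Proposition 4.8]{DMNO}. So Theorem \ref{wstar} also classifies split states with Haag duality by Lagrangian algebras, extending \cite{Og} to fusion categories.
\end{rem}

\section{Examples}\label{sec:ex}

We now realize the algebras $L(Q,\cF)$ of \ref{F3}. Put $\cB={}_Q\cD_Q$. In this section juxtaposition of objects, and of a morphism with an identity, denotes $\otimes_Q$. The symbol $\otimes$ is the tensor product of $\cD$.

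Choose $Y\in\cF$ containing $Q\oplus Q$ and every simple object of $\cF$. Let $r:Q\to Y\oY$ be the standard coevaluation, normalized to be an isometry. Let $r_l:Q\to Y^l\oY^l$ consist of $l$ nested copies of $r$.

The state will be a superposition of bracket sequences. An opening bracket carries $Y$, a closing bracket carries $\oY$, and matched brackets are joined by $r$. Infinitely many pairs cross each cut, and we describe these first.

\subsection{The stack}
For $a\in\cB$ define the Hilbert space
\[
\cK(a)=\bigoplus_{m\in\bbZ}\varinjlim_n\cB(Q,Y^{n+m}a\oY^n),
\]
with connecting isometries $\xi\mapsto(1_Y\,\xi\,1_{\oY})\circ r$. Regrouping the innermost leg gives commuting natural unitaries
\[
\theta:\cK(a)\to\cK(a\oY),\qquad\theta':\cK(a)\to\cK(Ya).
\]
Let $\Omega_0\in\cK(Q)$ be the class of $1_Q$. It is also represented by each $r_l$.

Define a $\rm W^*$-category $\cS$, generated by the objects $b\in\cD_Q$, as follows. The space $\cS(b,b')$ is the weakly closed span of the operators
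\[
\theta^{-l}g\,\theta^k,\qquad g\in\cD_Q(b\oY^k,b'\oY^l),
\]
from $\bigoplus_a\cK(a\otimes b)$ to $\bigoplus_a\cK(a\otimes b')$. Here $a$ runs over the simple left $Q$-modules. We give the displayed operator degree $l-k$. The category $\cD$ acts by $c\rhd b=c\otimes b$. This action is normal, since $c$ can be absorbed into $a$. Define $\cS'$ in the mirror way, from left $Q$-modules and $\theta'$.

\begin{lem}\label{comm}
The algebras $\End_{\cS'}(a)$ and $\End_\cS(b)$ act on $\cK(a\otimes b)$ as commutants of each other.
\end{lem}

\begin{proof}
By passing to corners we may assume $a=\overline b$. Consider the Doplicher--Roberts algebra \cite{DR}
\[
\mathcal O=\bigoplus_m\varinjlim_n\cD_Q(b\oY^n,b\oY^{n+m}).
\]
Let $\varphi$ be the state that is the normalized categorical trace in degree zero and vanishes in other degrees. For $x$ of degree $m$ we have $\varphi(x^*x)=(\dim_\cB Y)^m\varphi(xx^*)$, so $\varphi$ is a KMS state for the gauge action.

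Frobenius reciprocity identifies $\cK(\overline b\otimes b)$ with the GNS space of $\varphi$. The generators of $\End_\cS(b)$ become the left multiplications by homogeneous elements. Those of $\End_{\cS'}(\overline b)$ become the right multiplications, up to positive scalars. The claim is now Tomita's commutation theorem.
\end{proof}

The lemma extends to direct sums and subobjects, so it holds for all $a\in\cS'$ and $b\in\cS$.

\begin{lem}\label{stackcenter}
The full center of $\cS$ is $L(Q,\cF)$. That is, $\Nat_\cD(z\rhd-,\id_\cS)$ is the space in \ref{F3}, with the same multiplication.
\end{lem}

\begin{proof}
Let $\eta\in\Nat_\cD(z\rhd-,\id_\cS)$. It is determined by $\eta_Q$, since every $b$ is a summand of $b\rhd Q$. The gauge action on $\cS$ is by module automorphisms, so the Fourier components of $\eta$ are again module natural transformations. We may therefore assume that $\eta$ has degree $m$. We use the $2$-norm given by the trace in degree zero.

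Suppose $m\ne0$. Choose a projection $p\in\End_\cB(\oY)$ different from $0$ and $1$. Let $p_n=\theta^{-n}(1_{\oY^{n-1}}p)\theta^n\in\End_\cS(Q)$ be the copy of $p$ on the $n$-th leg. If $x\in\cS(z\otimes Q,Q)$ has degree $m$ and involves finitely many legs, then for large $n$
\[
x(z\rhd p_n)=p_{n+m}x,\qquad\|(p_{n+m}-p_n)x\|_2^2=2\tr(p)(1-\tr(p))\|x\|_2^2 .
\]
Approximate $\eta_Q$ in $2$-norm by such $x$. Since $\eta_Q(z\rhd p_n)=p_n\eta_Q$, we obtain $\eta_Q=0$.

Suppose $m=0$. Let $E_n$ be the trace preserving expectation onto the degree zero morphisms that involve $n$ legs. The expectation $E_0$ is bimodular over $\cD_Q$ and commutes with the action of $\cD$. Hence the maps $E_0(\eta_b)$ form a module natural transformation on $\cD_Q$. By \ref{F3}, $E_0(\eta_b)=f_b$ for a bimodule map $f:z\otimes Q\to Q$.

Naturality of $\eta$ with respect to $\theta^n$ gives $E_n(\eta_Q)=\theta^{-n}f_{\oY^n}\theta^n$. Now $ff^*$ is a scalar, and $f_bf_b^*$ is the same scalar for every $b$. So $\|E_n(\eta_Q)\|_2$ does not depend on $n$, and therefore $\eta_Q=E_0(\eta_Q)=f$. The case $n=1$ then reads $f_{\oY}=f1_{\oY}$. This is the condition in \ref{F3}, because $\oY$ contains every simple object of $\cF$.

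Conversely, that condition gives $f_{b\oY}=f_b1_{\oY}$ for all $b$. This says that $(f_b)$ commutes with $\theta$, so it is natural on $\cS$. Composition of these transformations corresponds to $\otimes_Q$.
\end{proof}

\subsection{The state}
Let $X_0=Q\oplus Y\oplus\oY\in\cB$, with inclusions $\iota_\so,\iota_\su,\iota_\sd$ of the three summands. After blocking, $X_0$ is a subobject of $X$ in $\cD$. For $b\in\cD_Q$ define an isometry $v_b\in\cS(b,bX_0)$ by
\begin{equation}\label{v}
v_b=\tfrac1{\sqrt2}(1_b\iota_\so)+\tfrac12(1_b\iota_\sd)\,\theta+\tfrac12(1_b\iota_\su)\,\theta^{-1}(1_br).
\end{equation}
It is natural in $b\in\cD_Q$, and $v_{c\otimes b}=c\rhd v_b$. Let $v^n_b:b\to bX_0^n$ be its $n$-fold iterate.

Give the letters $\so,\su,\sd$ the probabilities $\frac12,\frac14,\frac14$. In a word $w$ of length $n$, match $\su$ with $\sd$ as opening and closing brackets. The unmatched brackets then read $\sd^k\su^l$, and we say that $w$ has \emph{type} $(k,l)$. Let $\kappa_w:\oY^kY^l\to X_0^n$ be the isometry that places $r$ on each matched pair and includes the result in the summand $w$. Put
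\[
S^n_{k,l}=\sum_{w\text{ of type }(k,l)}\sqrt{\mathbb P(w)}\,\kappa_w=\sqrt{q_n(k,l)}\;\iota^n_{k,l}.
\]
Here $q_n(k,l)$ is the probability of the type. The $\iota^n_{k,l}$, for $k+l\le n$, are isometries with orthogonal ranges. Induction on $n$ gives
\begin{equation}\label{vn}
v^n_b=\sum_{k,l}(1_bS^n_{k,l})\,w_{k,l},\qquad w_{k,l}=\theta^{-l}(1_{b\oY^k}r_l)\,\theta^k .
\end{equation}
Indeed, a further letter $\su$ turns $w_{k,l}$ into $w_{k,l+1}$. A further letter $\sd$ turns $w_{k,0}$ into $w_{k+1,0}$, and turns $w_{k,l}$ into $(1r)w_{k,l-1}$ when $l>0$.

The next lemma says that operators on the chain can imitate the shift of the stack.

\begin{lem}\label{lift}
There are contractions $f_n\in\cB(X_0^n,\oY X_0^n)$ with $\|(1_bf_n)v_b^n-v^n_{b\oY}\theta\|\to0$.
\end{lem}

\begin{proof}
Take $f_n=\sum_{k+l<n}(1_{\oY}\iota^n_{k,l})(\iota^n_{k+1,l})^*$. We have $w_{k,l}\theta=w_{k+1,l}$. So by \eqref{vn} and orthogonality, the square of the norm in question is
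\[
\sum_{k,l}\Big(\sqrt{q_n(k+1,l)}-\sqrt{q_n(k,l)}\Big)^2\le\sum_{k,l}|q_n(k+1,l)-q_n(k,l)|.
\]
View a word as a lazy random walk. Then $k$ and $l$ are the heights of its initial and final points above its minimum. Start two walks at heights $0$ and $1$. Run them independently until they meet, and together afterwards. By recurrence they almost surely meet and later fall below all their previous values. From then on their types are $(k,l)$ and $(k+1,l)$. Hence the last sum tends to zero.
\end{proof}

Combining $v$ with the coaction $X_0\to X_0\otimes Q$ and the inclusion $X_0\subset X$ gives isometries $c\otimes Q\to c\otimes X\otimes Q$ in $\cS$, natural in $c\in\cD$. They define a module functor
\[
\Psi_R:\fR\to\cS,\qquad\Psi_R(c)=\varinjlim_n\,c\otimes X^n\otimes Q .
\]

\begin{lem}\label{dense}
The functor $\Psi_R$ is a completion.
\end{lem}

\begin{proof}
Let $\Lambda_k:\cD\to\fR$ be the functor at level $k$. For $b\in\cD_Q$, the coaction $b\to b\otimes Q$ followed by the canonical map into the limit is an isometry $V_b^k:b\to\Psi_R\Lambda_k(b)$. In particular $\Psi_R(1)$ is a generator. These isometries have three properties.
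\begin{enumerate}[label=(\alph*)]
\item They are natural for morphisms of $\cD_Q$.
\item $V^k_b=V^{k+1}_{bX_0}v_b$, under the inclusion $\Lambda_{k+1}(bX_0)\subset\Lambda_{k+1}(b\otimes X)=\Lambda_k(b)$.
\item For $c\in\cD$ and $b_k=c\otimes X^{k-1}\otimes X_0$, the ranges of the $V^k_{b_k}$ increase to all of $\Psi_R(c)$.
\end{enumerate}

Represent $\cS$ faithfully and normally on Hilbert spaces. Let $y$ be a bounded family of operators on the objects in the image of $\Psi_R$ that commutes with $\Psi_R(\fR)$. By the bicommutant theorem, it suffices to show that $y$ commutes with all morphisms of $\cS$ between these objects.

Put $y^k_b=(V^k_b)^*yV^k_b$. By (a), $y^k$ commutes with the morphisms of $\cD_Q$. Regard $1_bf_n$ as a morphism of $\fR$ of level $k+n$, and let $F_n$ be its image under $\Psi_R$. By (a), (b) and Lemma \ref{lift},
\[
F_nV^k_b\to V^k_{b\oY}\theta
\]
in norm. Since $F_n$ is a contraction and both sides of the limit involve isometries, also $F_n^*V^k_{b\oY}\theta\to V^k_b$. Therefore
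\[
y^k_{b\oY}\theta=\lim(V^k_{b\oY})^*yF_nV^k_b=\lim(V^k_{b\oY})^*F_nyV^k_b=\theta y^k_b .
\]
So $y^k$ is natural on all of $\cS$. Now (b) gives $y^k_b=v_b^*y^{k+1}_{bX_0}v_b=y^{k+1}_b$. By (c), $y$ is the restriction of the natural transformation $y^0$ of $\cS$.
\end{proof}

The mirror image of \eqref{v} is the isometry $v'$ in $\cS'$ obtained by exchanging left with right, $\theta$ with $\theta'$, and $\su$ with $\sd$. It gives a completion $\Psi_L:\fL\to\cS'$. Left and right extensions commute, so we obtain a representation of $\fA$:
\[
\pi(c)=\varinjlim_n\cK(Q\otimes X^n\otimes c\otimes X^n\otimes Q).
\]
Let $\Omega\in\pi(1)$ be the image of $\Omega_0$ under the comultiplication $Q\to Q\otimes Q$. Let $\omega$ be its vector state on $A$.

\begin{prop}\label{state}
The state $\omega$ is pure, is invariant under translations of the blocked chain, and satisfies Haag duality. Moreover $\cW_\pi\simeq\cS$ and $H_\omega\cong L(Q,\cF)$.
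\end{prop}

\begin{proof}
The representation $\pi$ is obtained by pairing $\Psi_L$ with $\Psi_R$ through $\cK$. Lemmas \ref{comm} and \ref{dense} therefore give Haag duality and $\cW_\pi\simeq\cS$. Proposition \ref{center} and Lemma \ref{stackcenter} compute $\Hom(\pi\lhd z,\pi)$. For $z=1$ this space is $\bbC$, so $\pi$ is irreducible and is the GNS representation of $\omega$. For general $z$ we get $H_\omega\cong L(Q,\cF)$.

Finally, $\cK(r)\Omega_0=\theta\theta'\Omega_0$. It follows that
\[
v\Omega_0=\tfrac1{\sqrt2}\iota_\so\Omega_0+\tfrac12\iota_\sd\theta\Omega_0+\tfrac12\iota_\su\theta'\Omega_0=v'\Omega_0 .
\]
So on any interval $I$ around the cut, $\Omega$ is represented by the vector $\Omega_I=v^{|I|}\Omega_0\in\cK(X_0^I)$, wherever the cut lies. For $x\in A_I$ we get
\begin{equation}\label{omega}
\omega(x)=\langle\Omega_I,\tilde x\,\Omega_I\rangle,
\end{equation}
where $\tilde x\in\End_\cB(X_0^I)$ is the compression of $1_Q\otimes x\otimes1_Q$ to $X_0^I\subset Q\otimes X^I\otimes Q$. This expression is translation invariant.
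\end{proof}

\subsection{The Hamiltonian}
Using $X_0X_0\subset X\otimes X$, define the projection
\[
h=1-\sum_{k+l\le2}\iota^2_{k,l}(\iota^2_{k,l})^*\in\End_\cD(X\otimes X).
\]
Let $h_j$ be its copy on the sites $j,j+1$. By \eqref{vn} and \eqref{omega}, $\omega(h_j)=0$. Thus $\omega$ is a frustration-free ground state of $\sum_jh_j$. On an open chain $J$ we add two boundary terms: the projection onto the letter $\sd$ at the first site, and onto the letter $\su$ at the last site.

\begin{prop}\label{open}
The kernel of the open chain Hamiltonian is the subobject $\iota^{|J|}_{0,0}:Q\to X^J$. Let $J$ be obtained from $I$ by adding $n\ge1$ sites on each side. Then for $x\in A_I$, the compression $(\iota^{|J|}_{0,0})^*x\,\iota^{|J|}_{0,0}$ is a scalar, and it tends to $\omega(x)$ as $n\to\infty$.
\end{prop}

\begin{proof}
The first statement is proved as in \cite{BCMNS}. A morphism $g:c\to X^J$ is killed by all $h_j$ exactly when it factors through $X_0^J$ and its components along words satisfy
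\[
g_{\cdots\su\so\cdots}=g_{\cdots\so\su\cdots},\qquad
g_{\cdots\sd\so\cdots}=g_{\cdots\so\sd\cdots},\qquad
g_{\cdots\su\sd\cdots}=\tfrac12\,r\circ g_{\cdots\so\so\cdots}.
\]
These relations express all components of type $(k,l)$ through the single component at $\sd^k\so\cdots\so\su^l$. The boundary terms force this component to vanish unless $k=l=0$. What remains is the range of $S^{|J|}_{0,0}$.

The compression of $x$ is a bimodule endomorphism of $Q$, so it is a scalar. Splitting words into three parts gives
\[
S^{|J|}_{0,0}=\sum_{i,j\ge0}\big(S^n_{0,i}\,1_{X_0^I}\,S^n_{j,0}\big)\circ\xi_{i,j},\qquad\xi_{i,j}\in\cB(Q,Y^iX_0^I\oY^j).
\]
The vectors $\xi_{i,j}$ have norm at most one and vanish if $|i-j|>|I|$. For $i,j\ge|I|$, formula \eqref{vn} shows that $\xi_{i,j}$ represents the component of $\Omega_I$ in the summand $m=i-j$ of $\cK(X_0^I)$. Put $q_n(i)=q_n(0,i)=q_n(i,0)$. Then
\begin{equation}\label{sum}
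(S^{|J|}_{0,0})^*x\,S^{|J|}_{0,0}=\sum_{i,j}q_n(i)q_n(j)\langle\xi_{i,j},\tilde x\,\xi_{i,j}\rangle .
\end{equation}

Let $T$ be the unilateral shift on $\ell^2(\bbZ_{\ge0})$, and let $P=(2+T+T^*)/4$. Then $q_n=P^n\delta_0$. The operator $P$ has spectrum $[0,1]$ and $\delta_0$ is cyclic for it, so $\langle q_n,Pq_n\rangle/\|q_n\|^2\to1$. Since $\|q_n-Tq_n\|^2=4\langle q_n,(1-P)q_n\rangle$, we get
\[
\|q_n-T^mq_n\|=o(\|q_n\|)\qquad\text{for each }m\ge0 .
\]
Consequently $\sum_iq_n(i)q_n(i+m)/\|q_n\|^2\to1$, and any fixed set of indices $i$ contributes $o(\|q_n\|^2)$. The operator $\tilde x$ preserves the summands of $\cK(X_0^I)$. Hence \eqref{sum}, divided by $\|q_n\|^2$, tends to $\langle\Omega_I,\tilde x\,\Omega_I\rangle=\omega(x)$. Dividing by the same expression for $x=1$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By \ref{F3}, $L\cong L(Q,\cF)$ for some $Q$ and $\cF$. Propositions \ref{state} and \ref{open} give everything except the type, which we arrange by adding two neutral stacks.

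Apply the construction to the trivial fusion category with $Y=\bbC^n$, for $n=2,3$. The site spaces are $\bbC^5$ and $\bbC^7$. The algebra $\mathcal O$ of Lemma \ref{comm} is the Cuntz algebra $\mathcal O_n$ with its KMS state. Its weak closure is the hyperfinite factor $R_{1/n}$ of type $\mathrm{III}_{1/n}$ \cite{Iz93}, and $R_{1/2}\,\overline\otimes\,R_{1/3}$ has type $\mathrm{III}_1$.

Block so that $X\supset X_0\otimes\bbC^5\otimes\bbC^7$, and use the tensor product of the three stacks and of the three isometries \eqref{v}. Lemma \ref{comm} persists by the commutation theorem for tensor products. The proof of Lemma \ref{dense} is unchanged, since each of the three shifts is imitated by its own $f_n$ tensored with identities. The full center is unchanged, because the two new algebras are factors on which $\cD$ acts trivially. For $h$ take the complement of the tensor product of the three allowed subobjects. Proposition \ref{open} then applies factor by factor.

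The new half-chain algebra is Morita equivalent to a tensor product of the old one with a $\mathrm{III}_1$ factor. So it has type $\mathrm{III}_1$, and the new state is critical.
\end{proof}

\subsection{Consequences}
Let $\nu$ be the product of the two neutral states just used. It is a critical state of an ordinary spin chain. Tensoring a pure state with $\nu$ preserves Haag duality and $H_\omega$, and makes the half-chain algebra type $\mathrm{III}_1$. Theorem \ref{A} therefore gives a classification with no assumption on the type.

\begin{cor}
Let $\omega,\omega'$ be pure states with Haag duality. Then $\omega\otimes\nu\approx\omega'\otimes\nu$ if and only if $H_\omega\cong H_{\omega'}$.
\end{cor}

\begin{ex}
Take $Q=1$ and $\cF=\cD$, so that $H_\omega=1$. Each site carries $1\oplus Y\oplus\oY$, and $h$ is written using only the coevaluation of $Y$.

The algebra of all quasi-local operators on an anyon chain is the extension of $A$ by a Lagrangian algebra $L_0\in\cZ(\cD)$ \cite{EJ}. The symmetric extension of $\omega$ has the induced representation of $\pi$ as its GNS representation. By Frobenius reciprocity its commutant is $\Hom(\pi\lhd L_0,\pi)=\cZ(\cD)(L_0,1)=\bbC$. So the extension is a pure symmetric state. This gives explicit, periodic, Hamiltonian examples of the gapless symmetric states whose existence was shown in \cite{EJ}, in particular for the Haagerup and extended Haagerup categories.
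\end{ex}

\end{document}
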